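\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\kk}{{\Bbbk}}
\newcommand{\KK}{{\mathbf K}}
\newcommand{\ocal}{{\mathcal O}}
\newcommand{\jcal}{{\mathcal J}}
\newcommand{\bcal}{{\mathcal B}}
\newcommand{\Ga}{\Gamma}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}{\setminus}
\newcommand{\Gr}{{\operatorname{Gr}}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rd}{{\mathrm d}}

\newtheorem{theo}{{\sc Theorem}}
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title[Hyperbolic linear sections of hypersurfaces]{Hyperbolic linear sections of
arbitrary smooth hypersurfaces of large degree}
\author{Claude}
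\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract} We prove a Bertini theorem for Kobayashi hyperbolicity. Let $Y$ be
any smooth hypersurface of degree $d\ge d_0(n)$ in $\PP^M$, where
$M\ge n^3+n^2+n-1$. Then the section of $Y$ by a generic $n$-plane is hyperbolic.
It satisfies a second main theorem truncated at level one, and its complement in the
plane is complete hyperbolic and hyperbolically embedded. The bound on $d$ does not
depend on $M$, and the bound on $M$ does not depend on $d$.
\end{abstract}

\maketitle

Shiffman and Zaidenberg \cite{ShZa} showed that a generic $n$-plane cuts the Fermat
hypersurface of degree $d$ in $\PP^M$ in a hyperbolic hypersurface when $M\ge 2n-2$
and $d\ge M^2$. Their proof rests on the description, due to Toda, Fujimoto and Green,
of all entire curves in the Fermat hypersurface. Later Siu \cite{Si} and Brotbek
\cite{Bk} proved Kobayashi's conjecture that a generic hypersurface of large degree in
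$\PP^n$ is hyperbolic, and B\'erczi and Kirwan \cite{BK} obtained a polynomial degree
bound. Guo, Hou and Xie have recently reached the optimal degree $2n-2$ for almost
every hypersurface when $n$ is large \cite{GHX1}, and they have proved the
Green--Griffiths--Lang conjecture for surfaces \cite{GHX2}. In higher dimensions that
conjecture is open, even for smooth hypersurfaces of large degree, and the results
above say nothing about a prescribed hypersurface other than the Fermat one.

We show that the phenomenon found in \cite{ShZa} holds for {\it every\/} smooth
hypersurface of large degree and dimension. Throughout, $n\ge2$, ``generic'' refers to
a nonempty Zariski open set, and
$$m_0=n^3+n^2+n\,.$$

\begin{theo}\label{main} There is an integer $d_0(n)$ with the following property.
Let $M\ge m_0-1$, and let $Y\subset\PP^M$ be a hypersurface of degree $d\ge d_0(n)$
that is smooth or, more generally, has singular locus of codimension at least $m_0$ in
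$\PP^M$. Then for a generic $n$-plane $P\subset \PP^M$, the hypersurface $X=Y\cap P$
is Kobayashi hyperbolic.
\end{theo}

If $M$ is very large compared with $d$, the plane sections of a smooth $Y$ include a
generic hypersurface of $\PP^n$ \cite{HMP,St}, and the conclusion follows from
\cite{Si,Bk}. For fixed $M$ the situation is quite different. The sections then form
a family whose dimension is bounded independently of $d$, whereas the nonhyperbolic
hypersurfaces form a family whose dimension grows like $d^n$ (for $n\ge3$).
Theorem~\ref{main} says that no smooth $Y$ has all its sections in the latter family.

We also obtain a quantitative result for the complement. Let $T_f(r)$ be the
characteristic function of an entire curve $f$, and let $N^{[1]}_f(r,X)$ be the
counting function of $f^{-1}(X)$ without multiplicities.

\begin{theo}\label{complement} There is a constant $c_0(n)>0$ such that, for $Y$ and
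generic $P$ as in Theorem~\ref{main}, every nonconstant holomorphic map $f:\C\to P$
satisfies
$$c_0(n)\,d\;T_f(r)\le N_f^{[1]}(r,X)$$
for all $r$ outside a set of finite length. The complement $P\sm X$ is complete
hyperbolic and hyperbolically embedded in $P$.
\end{theo}

For generic hypersurfaces, second main theorems truncated at level one are due to
Huynh, Vu and Xie \cite{HVX} and to Brotbek and Deng \cite{BD}.

Our theorems imply that any equation of large degree becomes hyperbolic when a bounded
number of generic powers is added to it.

\begin{cor}\label{waring} There is an integer $d_1(n)$ such that the following hold for
$d\ge d_1(n)$ and generic linear forms $h_1,\dots,h_m$ on $\C^{n+1}$.
\begin{enumerate}
\item If $G$ is any given form of degree $d$ and $m\ge m_0$, then the hypersurface
$G+h_1^d+\dots+h_m^d=0$ in $\PP^n$ is hyperbolic, and its complement is complete
hyperbolic and hyperbolically embedded.
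\item If $G=0$, the hypersurface is hyperbolic for every $m\ge 2n-1$, and the assertion
on the complement holds for every $m\ge 2n$.
\end{enumerate}
\end{cor}

Part (1) contains the Siu--Brotbek theorem, which is not used in the proof. Part (2)
removes, for large $d$, the restriction $m\le \sqrt d+1$ of \cite{ShZa}.

The theorems are deduced from a height inequality for algebraic curves in the space of
jets (Proposition~\ref{height}). If the inequality fails, Lemmas \ref{descent} and
\ref{siegel} produce many auxiliary equations of degree much smaller than $d$. By
differentiating these equations with respect to $P$, we find that the gradient of the
equation of $Y$ lies in a moving linear space of small dimension and small height.
Lemma~\ref{gauss} shows that this is incompatible with the smoothness of $Y$.

Several ingredients have known models. Varying the hypersurface goes back to Clemens
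\cite{Cl} and Voisin \cite{Vo}. In \cite{GHX1}, too, a contradiction comes from two
bounds on the height of a moving linear space, although both bounds are obtained there
by other means. Our dimension count is patterned on the use of jet projections in
\cite{NWY}. Lemma~\ref{descent} adapts a method of Esnault and Viehweg \cite{EV}, and
the passage to larger planes in Lemma~\ref{gauss} is the Grassmannian technique of
Riedl and Yang \cite{RY}.

\medskip We begin with some notation. The ground fields below are algebraically closed
of characteristic zero and have the cardinality of $\C$. They are therefore isomorphic
to $\C$, and we apply results of complex algebraic geometry to them.

Let $\Pi=\PP^n\times\PP^N$ and $R=n+N$. We use affine coordinates $(u,w)$ on $\Pi$,
and we denote the hyperplane classes of the two factors by $H$ and $L$. Fix a very
ample class $\Theta=eH+bL$. A polynomial has {\it level\/} $t$ if its degree is at most
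$te$ in $u$ and at most $tb$ in $w$, so that it is a section of $t\Theta$.

Let $\Ga\subset\Pi$ be an irreducible curve meeting the affine chart. We call
polynomials $G_1,\dots,G_j$ a {\it regular system\/} along $\Ga$ if they vanish on $\Ga$
and their differentials are independent at its generic point. In this case $\Ga$ lies
in a unique component $Z$ of their zero set. It has dimension $z=R-j$ and is smooth at
the generic point of $\Ga$. Suppose the $G_i$ have level $t$. Cramer's rule gives
polynomial vector fields $\xi_1,\dots,\xi_z$ that kill the $G_i$ and form a frame of
$T_Z$ at the generic point of $\Ga$. Their coefficients are $j\times j$ minors of the
Jacobian matrix, so each $\xi_i$ raises the level of a polynomial by at most $Rt$.

\begin{lem}\label{descent} Let $G_1,\dots,G_j$ be a regular system of level $t\ge1$
along $\Ga$. Suppose that, for some $\nu\ge1$, there is a polynomial $Q$ of level $\nu$
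such that $Q|_Z$ is nonzero and vanishes to order at least $\nu$ along $\Ga$. Then the
system extends to a regular system $G_1,\dots,G_{j+1}$ of level $(R+2)^2t$.
\end{lem}

\begin{proof} We use the following properties of the multiplier ideal $\jcal(\Delta)$
of an effective $\Q$-divisor $\Delta$ on a smooth variety \cite[\S\S 9.3--9.5]{La}.
\begin{itemize}
\item[(i)] $\jcal(\Delta)$ vanishes at $p$ if $v(\Delta)$ is at least the log
discrepancy of $v$ for some divisorial valuation $v$ centered at $p$.
\item[(ii)] If $S$ is a smooth divisor not contained in the support of $\Delta$, and
$0\le a<1$, then $\jcal(\Delta|_S)\subset\jcal(\Delta+aS)\cdot\ocal_S$.
\item[(iii)] On $\Pi$, if $s\Theta-\Delta$ is ample, then
$\jcal(\Delta)\otimes\ocal(K_\Pi+(s+R)\Theta)$ is globally generated. The term $K_\Pi$
may be omitted, since $-K_\Pi$ is globally generated.
\end{itemize}

Let $\mu\ge\nu$ be the order of $Q|_Z$ at a generic point $p\in\Ga$, and put
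$$\Delta=\Big(1-\frac1{R\mu}\Big)\sum_{i=1}^j\dv G_i+\frac{R+1}{\mu}\dv Q\,.$$
By (iii), $\jcal(\Delta)$ is generated by polynomials of level $Rt+2R+2$.

Complete the $G_i$ to local coordinates at $p$. Let $v$ be the monomial valuation
giving weight $\mu$ to each $G_i$ and weight $1$ to the other $z$ coordinates. Its log
discrepancy is $j\mu+z$. Since $v(Q)\ge\mu$, we have $v(\Delta)\ge j\mu+R$. Hence
$\jcal(\Delta)$ vanishes on $\Ga$, by (i).

Now apply (ii) repeatedly near $p$, first to the divisors $G_i=0$, and then, with
$a=0$, to generic hyperplane sections through $p$. We arrive at a smooth curve germ in
$Z$ with the divisor $(R+1)p$, whose multiplier ideal is $\mathfrak m_p^{R+1}$. Thus
one of our generators $Q_1$ of $\jcal(\Delta)$ has order at most $R+1$ at $p$ on $Z$.
The order $\mu_1$ of $Q_1|_Z$ along $\Ga$ therefore satisfies $1\le\mu_1\le R+1$.
Applying a suitable product of $\mu_1-1$ of the fields $\xi_i$ to $Q_1$, we obtain a
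polynomial $G_{j+1}$ that has order exactly $1$ along $\Ga$ on $Z$. Its level is at most
$Rt+2R+2+R^2t\le (R+2)^2t$.
\end{proof}

\begin{lem}\label{siegel} Given $n$, $N$ and $0<\ep\le1$, there are $\eta>0$ and $d_2$
with the following property. Let $d\ge d_2$ and $1\le k\le n$. Suppose that the
projection of $\Ga$ to $\PP^n$ lies in a $k$-plane and that
$$L\cdot\Ga\le\eta\, d\,(H\cdot\Ga)\,.$$
Then there is a regular system $G_1,\dots,G_j$ along $\Ga$, with $j\le n+N-k$, such that
\begin{equation}\label{smalldeg}
(\deg_uG_i)(H\cdot\Ga)+(\deg_wG_i)(L\cdot\Ga)\le\ep\, d\,(H\cdot\Ga)\qquad(1\le i\le j),
\end{equation}
and such that no $k$ polynomials $E_1,\dots,E_k$ of degree at most $d$ in $u$ and at
most $n$ in $w$ extend it to a regular system.
\end{lem}

\begin{proof} Note that $H\cdot\Ga>0$. Put $t=(R+2)^{2R}$ and
$e=\lfloor\ep d/(2t)\rfloor$, and take $d_2$ so large that $e\ge\ep d/(4t)$ for
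$d\ge d_2$. Choose an integer $b\ge n$ with
\begin{equation}\label{b}
3(1+Rt)^R\,(8t/\ep)^n\,\frac nb<\frac1{R!}\,,
\end{equation}
and put $\eta=\ep/(4tb)$. Then $\Theta=eH+bL$ satisfies
$\Theta\cdot\Ga\le 2e(H\cdot\Ga)$, so every polynomial of level $t$ satisfies
\eqref{smalldeg}.

Start with the $n-k$ linear equations of the $k$-plane, which have level $1$. Suppose
that we have extended them to a regular system $G_1,\dots,G_j$ of level $t$, and that
$G_1,\dots,G_j,E_1,\dots,E_k$ is still regular for some $E_l$ as in the statement. Then
$j+k\le R-1$. We shall construct a polynomial $Q$ as in Lemma~\ref{descent}. That lemma
then adds one equation and multiplies the level by $(R+2)^2$. The process must stop with
$j\le R-k$, after fewer than $R$ steps, so the level never exceeds $t$.

Let $Z_1$ be the component of $Z\cap\{E_1=\dots=E_k=0\}$ containing $\Ga$. It has
dimension $z-k\ge1$. Since $Z$ lies over a $k$-plane, $H^{k+1}\cdot Z=0$. The classes
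$\Theta-eH$ and $\Theta-bL$ are nef, so B\'ezout's theorem gives
\begin{equation}\label{bezout}
\begin{aligned}
H\,\Theta^{z-k-1}\cdot Z_1&\le H\,(dH+nL)^k\,\Theta^{z-k-1}\cdot Z\\
&\le\frac1e\sum_{a=0}^{k-1}\binom ka\Big(\frac de\Big)^a\Big(\frac nb\Big)^{k-a}\,
\Theta^z\cdot Z\ \le\ \frac{n}{eb}\,(8t/\ep)^n\,\Theta^z\cdot Z\,.
\end{aligned}
\end{equation}

Number the fields $\xi_i$ so that $\xi_1,\dots,\xi_k$ span the normal space of $Z_1$ in
$Z$ at the generic point of $\Ga$. Let $\ell$ be a generic linear form on $\PP^n$. It
meets $\Ga$ transversally in $H\cdot\Ga$ distinct points, at which all the above
genericity conditions hold. For a large integer $\nu$, put $\nu'=(1+Rt)\nu$ and
$\lambda=3e\nu'$. We impose the following conditions on a polynomial $Q$ of level $\nu$:
\begin{equation}\label{conditions}
(\xi_1^{\al_1}\cdots\xi_k^{\al_k}Q)|_{Z_1}\in
\ell^\lambda\cdot H^0(Z_1,\nu'\Theta-\lambda H)\qquad\text{for }\ \al_1+\dots+\al_k<\nu\,.
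\end{equation}

Let $Z_2$ be the divisor of $\ell$ on $Z_1$. The space on the right of
\eqref{conditions} has codimension at most
$$\sum_{i=0}^{\lambda-1}h^0(Z_2,\nu'\Theta-iH)\le\lambda\,h^0(Z_2,\nu'\Theta)$$
in $H^0(Z_1,\nu'\Theta)$. There are at most $\nu^k$ multi-indices $\al$. By
\eqref{bezout}, the number of linear conditions is thus at most
$$\Big(3(1+Rt)^R\,(8t/\ep)^n\,\frac nb+o(1)\Big)\,\nu^z\,\Theta^z\cdot Z
\qquad(\nu\to\infty).$$
The restrictions to $Z$ of the polynomials of level $\nu$ form a space of dimension
$(1/z!+o(1))\,\nu^z\,\Theta^z\cdot Z$. By \eqref{b}, for large $\nu$ there is a solution
$Q$ of \eqref{conditions} with $Q|_Z\ne0$.

Let $\Xi$ be any product of fewer than $\nu$ of the fields $\xi_1,\dots,\xi_z$. Near a
point of $\Ga\cap\{\ell=0\}$, the function $(\Xi Q)|_{Z_1}$ is obtained by applying
differential operators of order less than $\nu$ on $Z_1$ to the functions in
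\eqref{conditions} and summing. It is therefore divisible by $\ell^{\lambda-\nu}$ there.
So $\Xi Q$ is a section of $\nu'\Theta$ with at least
$$(\lambda-\nu)(H\cdot\Ga)>2e\nu'(H\cdot\Ga)\ge\nu'\,\Theta\cdot\Ga$$
zeros on $\Ga$, and it vanishes on $\Ga$. Hence $Q|_Z$ has order at least $\nu$
along $\Ga$, as required.
\end{proof}

From now on $F$ is a form of degree $d$ with complex coefficients, and $A$ is a matrix
of indeterminates with $n+1$ columns and one row for each variable of $F$. The image of
$A$ is the generic $n$-plane. We let $\kk$ be the algebraic closure of $\C(A)$, and $K$
the function field of a smooth projective curve over $\kk$.

The {\it height\/} $h(w)$ of $w\in K^N$ is the degree of the pullback of $\ocal(1)$
under the map $(1:w)$ from the curve to $\PP^N$. The height of a subspace of $K^m$ is
defined in the same way from its Pl\"ucker coordinates. For a polynomial $G$ over $\kk$
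we have
\begin{equation}\label{polyheight}
h\big(G(u,w)\big)\le(\deg_uG)\,h(u)+(\deg_wG)\,h(w)\,.
\end{equation}
For $u\in K^n$ we always write $x=(1,u)\in K^{n+1}$.

\begin{lem}\label{gauss} Let $F$ be a nonsingular form of degree $d\ge2$ in $m$
variables. Let $u\in K^n$ satisfy $h(u)>0$, and put $p=[Ax]\in\PP^{m-1}(K)$. Let
$W\subset K^m$ be a subspace of dimension $\rho$ containing $\nabla F(Ax)$. Suppose that
the field $\C(p,W)$ has transcendence degree at most $q$ over $\C(p)$, and that
$m\ge 2n+q+\rho-1$. Then
$$h(W)\ge\frac{d-1}{2(m+q)}\,h(u)\,.$$
\end{lem}

\begin{proof} Let $V\subset\PP^{m-1}\times\Gr(\rho,m)$ be the complex variety with
generic point $(p,W)$, so that $\dim V\le m-1+q$. Let $H$ and $L$ be the hyperplane and
Pl\"ucker classes, and put $D=(d-1)H$. Spreading out our curve, we get an irreducible
family of complex curves $C\to V$ dominating $V$, with $H\cdot C=h(u)$ and
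$L\cdot C=h(W)$. Each curve lies over an $n$-plane $P_C\subset\PP^{m-1}$, and these
planes are dense in the Grassmannian $\mathbb G$ of $n$-planes.

We first show that the curves cover suitable linear slices of $V$. The variety $I$ of
pairs $(a,P)\in V\times\mathbb G$ with $a$ lying over $P$ is a bundle over $V$ with
fiber $\Gr(n,m-1)$. Its dimension is $\dim V+\dim\mathbb G-(m-1-n)$. The pairs
$(a,P_C)$ with $a\in C$ form an irreducible constructible subset of dimension at least
$\dim\mathbb G+1$ that dominates $V$. It thus has codimension at most $\gamma:=n+q-1$
in the generic fiber of $I\to V$.

A nonempty constructible subset of $\Gr(n,m-1)$ of codimension at most $\gamma$ meets
a generic sub-Grassmannian $\Gr(n,n+\gamma)$. Indeed, every Schubert class of
codimension at most $\gamma$ restricts to a nonzero Schubert class on
$\Gr(n,n+\gamma)$, and Kleiman's transversality theorem applies. Consequently, if
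$a\in V$ is generic and $P'$ is a generic $(n+\gamma)$-plane through its projection,
some curve $C$ through $a$ lies over $P'$.

The pairs $(a,P')$ form an irreducible variety dominating the Grassmannian of
$(n+\gamma)$-planes. Let $P'$ now be generic, and let $V'\subset V$ be its preimage. It
follows that $V'$ is nonempty, and that each of its components is densely covered by
curves of our family. The codimension of $P'$ is
$$\beta=m-2n-q\ge\rho-1\,,$$
and $V'$ has class $H^\beta\cdot V$ and pure dimension $s$, where $1\le s<m+q$.

Next consider the flag variety of pairs $(y,W)$, where $y\subset W\subset\C^m$,
$\dim y=1$ and $\dim W=\rho$. Since $F$ is nonsingular, $(p,W)\mapsto(\nabla F(p),W)$ is
a morphism from $V$ to this variety. The hyperplane class of $y$ pulls back to $D$, and
we denote it by $D$ as well. Fix subspaces $\Lambda\subset\Lambda'\subset\C^m$ of
codimensions $\rho$ and $\rho-1$. The divisor $\{W\cap\Lambda\ne0\}$ has class $L$. It
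does not contain the irreducible variety $\{y\subset\Lambda'\}$, of class $D^{\rho-1}$,
but it does contain $\{y\subset\Lambda\}$, of class $D^\rho$. Hence
$LD^{\rho-1}-D^\rho$ is effective, and by Kleiman's theorem so is its pullback to $V$.
As $\beta\ge\rho-1$ and $L,D$ are nef, we conclude that
$$D^s\cdot V'\le LD^{s-1}\cdot V'\le\dots\le L^{s-1}D\cdot V'\le L^s\cdot V'\,.$$

These numbers are not all zero, because $L+D$ is ample on $V$. So some component $S$ of
$V'$ satisfies $2L^s\cdot S>L^{s-1}D\cdot S$. Siu's criterion \cite[Theorem 2.2.15]{La}
states that a difference $D_1-D_2$ of nef $\Q$-divisors on an $s$-dimensional projective
variety is big if $D_1^s>sD_1^{s-1}D_2$. Thus $L-\frac1{2s}D$ is big on $S$. It has
nonnegative degree on a curve $C\subset S$ through a generic point of $S$, which gives
$h(W)\ge(d-1)h(u)/(2s)$.
\end{proof}

We can now state the height inequality. For $1\le k\le n$ and a $k$-tuple
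$v=(v_1,\dots,v_k)$ of vectors with $n+1$ components, define polynomials $E_l$ by
$$F\big(A(x+\zeta v_1+\dots+\zeta^kv_k)\big)=\sum_{l\ge0}E_l(A,u,v)\,\zeta^l\,.$$
Note that $E_l$ has degree at most $d$ in $u$ and at most $l$ in $v$.

\begin{prop}\label{height} There are a rational number $c>0$ and an integer $d_3$,
depending only on $n$, with the following property. Let $F$ be the equation of a
hypersurface $Y$ as in Theorem~\ref{main}, of degree $d\ge d_3$. Let $u\in K^n$ and
$v_1,\dots,v_k\in K^{n+1}$. Suppose that $(1:u)$ lies in a $k$-plane defined over $\kk$,
that $x,v_1,\dots,v_k$ are linearly independent over $K$, and that
$$E_1(A,u,v)=\dots=E_k(A,u,v)=0\,.$$
Then $h(v)\ge c\,d\,h(u)$.
\end{prop}

\begin{proof} Let $A_1$ and $A_2$ be matrices of independent indeterminates, of sizes
$(M+1)\times m_0$ and $m_0\times(n+1)$. The entries of $A_1A_2$ are algebraically
independent, so after extending $\kk$ we may take $A=A_1A_2$. By Bertini's theorem,
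$F\circ A_1$ is a nonsingular form over the algebraic closure of $\C(A_1)$, which is
isomorphic to $\C$. We may therefore assume that $F$ is a nonsingular form in $m=m_0$
variables.

Suppose the proposition is false. Then, for some $k$, there is a sequence of data
$F_i,d_i,K_i,u_i,v_i$ satisfying the hypotheses, with $d_i\to\infty$ and
$h(v_i)<d_ih(u_i)/i$. Let $\KK$ be the ultraproduct of the fields $K_i$ along a
nonprincipal ultrafilter. We omit the index $i$ when we regard a sequence as an object
over $\KK$. Call $a=(a_i)\in\KK$ {\it small\/} if $h(a_i)/(d_ih(u_i))\to0$ along the
ultrafilter. The small elements form a subfield $\KK_0$, which contains the entries of
$A$, $u$ and $v$.

\smallskip
{\it Claim.\/} Let $w\in\KK_0^N$. For each $i$, let $\mathcal E_i$ be a tuple, of fixed
length, of complex polynomials in $(A,u,w)$ that have degree at most $d_i$ in $u$ and at
most $n$ in $w$, and that vanish at $(A,u_i,w_i)$. Then there is a $\KK$-vector space
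$T$ of tangent vectors $(\dot A,\dot u,\dot w)$, defined by at most $n+N-k$ linear
equations with small coefficients, such that:
\begin{itemize}
\item[(a)] $(\delta A,\delta u,\delta w)\in T$ for every sequence $\delta=(\delta_i)$
of $\C$-derivations $K_i\to K_i$;
\item[(b)] the total differential $\rd\mathcal E$ has rank less than $k$ on $T$.
\end{itemize}

To prove this, apply Lemma~\ref{siegel} over $\kk$ to the image of the curve under
$(u_i,w_i)$. Since $w$ is small, we can do so with numbers $\ep_i$ tending to $0$ along
the ultrafilter. We obtain polynomials $G_1,\dots,G_j$, where $j$ may be taken
independent of $i$. The derivations $\partial/\partial A_{\al\beta}$ of $\C(A)$ extend
uniquely to $\kk$, and so they act on the coefficients of these polynomials. Define $T$
by the equations
$$\sum_{\al,\beta}\frac{\partial G_a}{\partial A_{\al\beta}}(u,w)\,\dot A_{\al\beta}
+\frac{\partial G_a}{\partial u}(u,w)\,\dot u
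+\frac{\partial G_a}{\partial w}(u,w)\,\dot w=0\qquad(1\le a\le j).$$
The coefficients are small by \eqref{smalldeg} and \eqref{polyheight}. Differentiating
$G_a(u,w)=0$ gives (a). Every $\partial/\partial A_{\al\beta}$ extends further to $K_i$.
Hence $T$ is spanned by $T\cap\{\dot A=0\}$ together with the vectors in (a). The latter
are killed by $\rd\mathcal E$, and on $T\cap\{\dot A=0\}$ the rank of $\rd\mathcal E$ is
less than $k$ by Lemma~\ref{siegel}. This proves the claim.

\smallskip
We use the claim twice. First take $w=v$ and $\mathcal E=(E_1,\dots,E_k)$, so that
$n+N-k=n(k+1)$. By (b), some combination $a_1\rd E_1+\dots+a_l\rd E_l$ with $a_l\ne0$
vanishes on $T$. It is thus a $\KK$-linear combination of at most $n(n+1)$ linear forms
with small coefficients. By linear independence, there is a row vector $\varphi$ with
small entries such that
$$\varphi x=\varphi v_1=\dots=\varphi v_{l-1}=0\,,\qquad\varphi v_l=1\,.$$
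Put $y=\nabla F(Ax)\ne0$. For a column vector $g\in\KK^m$, evaluate on the tangent vector
$(g\varphi,0,0)$. The forms $\rd E_1,\dots,\rd E_{l-1}$ give $0$, and $\rd E_l$ gives
$y\cdot g$. Therefore $y$ is a $\KK$-linear combination of at most $n(n+1)$ vectors in
$\KK_0^m$.

Let $\rho\le n(n+1)$ be the dimension of the $\KK_0$-span of the entries of $y$. After
permuting the variables we can write $y=(y',y'')$, where the $\rho$ entries of $y'$ are
linearly independent over $\KK_0$, and
\begin{equation}\label{relation} y''-wy'=0\end{equation}
for a matrix $w$ with small entries.

Now apply the claim to this $w$ and to the equations \eqref{relation}, obtaining a new
space $T$. Let
$$\bcal=\{\dot w:\ (\dot A,\dot u,\dot w)\in T\ \text{ and }\
\dot Ax+A\dot x\in\KK\cdot Ax\ \text{ for some }\dot A,\dot u\}\,.$$
This space of matrices is defined over $\KK_0$. For a tangent vector as in its
definition, Euler's identity shows that $\dot y$ is a multiple of $y$, so the
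differential of \eqref{relation} equals $-\dot wy'$. By (b), $\dim\bcal y'\le n-1$.

Over an algebraic closure of $\KK$, consider the variety of all vectors $g$ with
$\dim\bcal g\le n-1$. It is defined over $\KK_0$, and hence so is its linear span. The
span contains $y'$, which satisfies no linear relation over $\KK_0$, so it is the whole
space. We can thus complete $y'$ to a basis $y',g_2,\dots,g_\rho$ with
$\dim\bcal g_a\le n-1$ for all $a$. It follows that
$$\dim\{\dot w\in\bcal:\ \dot wy'=0\}\le q:=(\rho-1)(n-1)\,.$$

Put $p_i=[Ax_i]$. If the derivations $\delta_i$ vanish on $\C(p_i)$, then
$\delta w\in\bcal$ by (a), and $(\delta w)y'=0$ by \eqref{relation}. Hence, for almost all
$i$ in the sense of the ultrafilter, $\C(p_i,w_i)$ has transcendence degree at most $q$
over $\C(p_i)$. The graph $W_i\subset K_i^m$ of $w_i$ has dimension $\rho$ and contains
$\nabla F_i(Ax_i)$, and
$$2n+q+\rho-1=n(\rho+1)\le n^3+n^2+n=m\,.$$
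Lemma~\ref{gauss} now gives, for almost all $i$,
$$\frac{d_i-1}{2(m+q)}\,h(u_i)\le h(W_i)\le\rho\,h(w_i)\,.$$
This contradicts the smallness of $w$.
\end{proof}

\smallskip\noindent{\it Proof of Theorem \ref{main}:\/}
Assume $d\ge d_3$. Let $U$ be the space of complex $(M+1)\times(n+1)$ matrices, and fix
$1\le k\le n$. Let $J$ be the complex algebraic set of triples $(A,u,v)$, $A\in U$, such
that $x,v_1,\dots,v_k$ are linearly independent and $E_1=\dots=E_k=0$. Define
$$\sigma:J\to U\times\Gr(k+1,n+1)\,,\qquad
\sigma(A,u,v)=\big(A,\operatorname{span}(x,v_1,\dots,v_k)\big)\,.$$
We claim that for generic $A\in U$, every meromorphic map $(u,v)$ on $\C$ whose generic
values lie in a single fiber of $\sigma$ over $A$ satisfies
\begin{equation}\label{nev} \tfrac12\,c\,d\;T_u(r)\le T_v(r)+O(1)\,.\end{equation}
Here $T_u$ and $T_v$ are the characteristic functions of $(1:u)$ and $(1:v)$.

Let $Z\subset J$ be an irreducible closed subset dominating $U$, and let $B$ be the
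closure of $\sigma(Z)$. Let $\wt Z$ be a resolution of the closure of $Z$ in
$B\times\PP^n\times\PP^{k(n+1)}$. The class $L-cdH$ is pseudoeffective on each component
of the geometric generic fiber of $\wt Z\to B$. Otherwise, by \cite[Theorem 0.2]{BDPP},
it would have negative degree on the members of a covering family of curves. One such
curve meets $Z$ and is defined over a finite extension of $\C(B)$, a field containing
the function field of $U$. Specializing it to $\kk$ would contradict
Proposition~\ref{height}.

Since $L+H$ is big on these components, so is $L-\frac12cdH$. A multiple of the latter
class therefore has a nonzero section over a dense open subset $B^\circ\subset B$. Choose
a dense open set $Z^\circ\subset Z\cap\sigma^{-1}(B^\circ)$ over which the resolution is
an isomorphism and the section has no zeros. By the First Main Theorem, \eqref{nev} holds
for each map as above whose generic values lie in $Z^\circ$. By Noetherian induction,
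$J$ is the union of finitely many such sets $Z^\circ$ and of a closed set that does not
dominate $U$. This proves the claim.

Take $A$ of rank $n+1$ for which the claim holds for every $k$ and in each of the $n+1$
standard affine charts of $\PP^n$. Identify $\PP^n$ with the image $P$ of $A$, so that
$X=\{\Phi=0\}$ with $\Phi=F\circ A$. Let $f=(f_0,\dots,f_n)$ be a reduced representation
of a nonconstant entire curve in $\PP^n$, and let $k\ge1$ be the dimension of the
projective span of its image. We may assume that $f_0\not\equiv0$. Put
$x=(1,u)=f/f_0$.

We write $S(r)$ for any quantity that is $o(T_f(r))$ outside a set of finite length. By
the lemma on the logarithmic derivative \cite{NW}, we have $m(r,\psi^{(l)}/\psi)=S(r)$
whenever $\psi\not\equiv0$ is a polynomial in $u$. (If $f$ is rational, this proximity
function is bounded.)

Suppose that $f(\C)\subset X$, and put $v_l=x^{(l)}/l!$. Since $\Phi(x)\equiv0$, we have
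$E_l(A,u,v)\equiv0$ for $l\le k$. By the Wronskian criterion, $x,v_1,\dots,v_k$ is
generically a basis of the linear span of $f$. So \eqref{nev} applies. On the other hand,
the proximity function of $\|v\|$ is at most that of $\|x\|$ plus $S(r)$, and the pole
divisor of $v$ is at most $k+1$ times that of $x$. Hence
$$\tfrac12\,c\,d\;T_f(r)\le (n+1)T_f(r)+S(r)\,,$$
which is impossible when $cd\ge4(n+1)$. Take $d_0(n)\ge\max\{d_3,4(n+1)/c\}$. Then $X$
contains no nonconstant entire curve, and it is hyperbolic by Brody's theorem \cite{Br}.\qed

\bigskip\noindent{\it Proof of Theorem \ref{complement}:\/}
Keep $A$, $\Phi$, $f$, $k$ and $x$ as above. By Theorem~\ref{main}, $\Phi(f)\not\equiv0$.
Away from the zeros of $\Phi(f)$ we have local lifts $\wt f=\Phi(f)^{-1/d}f$, which
satisfy $\Phi(\wt f)=1$. Put
$$v_l=\frac{\wt f^{(l)}}{l!\,\wt f_0}
=\frac1{l!\,f_0}\Big(\partial-\frac{\Phi(f)'}{d\,\Phi(f)}\Big)^lf
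=\frac1{l!}\Big(\partial-\frac{\Phi(x)'}{d\,\Phi(x)}\Big)^lx\qquad(1\le l\le k),$$
where $\partial$ is differentiation on $\C$. These vectors are single-valued and
meromorphic. Since $\Phi(\wt f)$ is constant, $E_1=\dots=E_k=0$ along $(u,v)$. Again
$x,v_1,\dots,v_k$ is generically a basis of the linear span of $f$, so \eqref{nev} holds.

The last expression for $v_l$ shows that the proximity function of $\|v\|$ is at most
that of $\|x\|$ plus $S(r)$. The middle one shows that the pole divisor of $v$ is at most
the divisor of $f_0$ plus $k$ times the reduced divisor of $\Phi(f)$. Therefore
$$\tfrac12\,c\,d\;T_f(r)\le T_f(r)+nN^{[1]}_f(r,X)+S(r)\,.$$
Since $cd>4$, the asserted inequality follows with $c_0(n)=c/(4n)$. In particular,
neither $X$ nor $P\sm X$ contains a nonconstant entire curve. By Green's theorem
\cite{Gr}, this implies that $P\sm X$ is complete hyperbolic and hyperbolically embedded
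in $P$.\qed

\bigskip\noindent{\it Proof of Corollary \ref{waring}:\/}
The singular locus of the hypersurface $G(x)+y_1^d+\dots+y_m^d=0$ in $\PP^{n+m}$ lies in
$\{y=0\}$, so it has codimension at least $m$. A generic $n$-plane is the graph
$y_j=h_j(x)$ of generic linear forms. Thus (1) follows from Theorems \ref{main} and
\ref{complement}, and so does (2) for $m\ge m_0$. Theorems 1 and 2 of \cite{ShZa} give
the two conclusions of (2) for $d\ge(m-1)^2$ and $d\ge m^2-m+1$, respectively. These
cover the values $m<m_0$ if we take $d_1(n)=\max\{d_0(n),m_0^2\}$.\qed

\begin{rem} Our bounds are not claimed to be sharp, and the limiting argument in
Proposition~\ref{height} gives no numerical value for $d_0(n)$ or $c_0(n)$. For $n\ge3$,
Theorem~\ref{main} fails for $M=2n-3$ in every degree, since the Fermat hypersurface then
contains an $(n-2)$-plane, which meets every $n$-plane in at least a line. We do not know
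whether the condition $M\ge2n-2$ of \cite{ShZa} suffices for all smooth hypersurfaces of
large degree. The variation of $P$ is essential to our argument, which does not prove the
Green--Griffiths--Lang conjecture for $Y$ itself.
\end{rem}

\begin{thebibliography}{GHX2}

\bibitem[BK]{BK} G. B\'erczi and F. Kirwan, Non-reductive geometric invariant theory and
hyperbolicity, {\it Invent. Math.} 235 (2024), 81--127.

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, The
pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira
dimension, {\it J. Algebraic Geom.} 22 (2013), 201--248.

\bibitem[Br]{Br} R. Brody, Compact manifolds and hyperbolicity, {\it Trans. Amer. Math.
Soc.} 235 (1978), 213--219.

\bibitem[Bk]{Bk} D. Brotbek, On the hyperbolicity of general hypersurfaces, {\it Publ.
Math. IH\'ES} 126 (2017), 1--34.

\bibitem[BD]{BD} D. Brotbek and Y. Deng, Kobayashi hyperbolicity of the complements of
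general hypersurfaces of high degree, {\it Geom. Funct. Anal.} 29 (2019), 690--750.

\bibitem[Cl]{Cl} H. Clemens, Curves on generic hypersurfaces, {\it Ann. Sci. \'Ecole
Norm. Sup.} 19 (1986), 629--636.

\bibitem[EV]{EV} H. Esnault and E. Viehweg, Sur une minoration du degr\'e
d'hypersurfaces s'annulant en certains points, {\it Math. Ann.} 263 (1983), 75--86.

\bibitem[Gr]{Gr} M. Green, The hyperbolicity of the complement of $2n+1$ hyperplanes in
general position in $\PP_n$, and related results, {\it Proc. Amer. Math. Soc.} 66 (1977),
109--113.

\bibitem[GHX1]{GHX1} B. Guo, L. Hou and S.-Y. Xie, Kobayashi hyperbolicity conjecture,
arXiv:2612.13488.

\bibitem[GHX2]{GHX2} B. Guo, L. Hou and S.-Y. Xie, Entire curves on surfaces of log
general type, arXiv:2612.24584.

\bibitem[HMP]{HMP} J. Harris, B. Mazur and R. Pandharipande, Hypersurfaces of low degree,
{\it Duke Math. J.} 95 (1998), 125--160.

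\bibitem[HVX]{HVX} D. T. Huynh, D.-V. Vu and S.-Y. Xie, Entire holomorphic curves into
projective spaces intersecting a generic hypersurface of high degree, {\it Ann. Inst.
Fourier} 69 (2019), 653--671.

\bibitem[La]{La} R. Lazarsfeld, {\it Positivity in algebraic geometry I, II}, Springer,
Berlin, 2004.

\bibitem[NW]{NW} J. Noguchi and J. Winkelmann, {\it Nevanlinna theory in several complex
variables and Diophantine approximation}, Springer, Tokyo, 2014.

\bibitem[NWY]{NWY} J. Noguchi, J. Winkelmann and K. Yamanoi, The second main theorem for
holomorphic curves into semi-abelian varieties, {\it Acta Math.} 188 (2002), 129--161.

\bibitem[RY]{RY} E. Riedl and D. Yang, Applications of a Grassmannian technique to
hyperbolicity, Chow equivalency, and Seshadri constants, {\it J. Algebraic Geom.} 31
(2022), 1--12.

\bibitem[ShZa]{ShZa} B. Shiffman and M. Zaidenberg, Hyperbolic hypersurfaces in $\PP^n$
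of Fermat-Waring type, {\it Proc. Amer. Math. Soc.} 130 (2002), 2031--2035.

\bibitem[Si]{Si} Y.-T. Siu, Hyperbolicity of generic high-degree hypersurfaces in complex
projective space, {\it Invent. Math.} 202 (2015), 1069--1166.

\bibitem[St]{St} J. Starr, Fano varieties and linear sections of hypersurfaces, preprint,
2006.

\bibitem[Vo]{Vo} C. Voisin, On a conjecture of Clemens on rational curves on
hypersurfaces, {\it J. Differential Geom.} 44 (1996), 200--213.

\end{thebibliography}

\end{document}
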